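\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcounter{step}[theorem]
\newenvironment{step}{\par\refstepcounter{step}\noindent\textbf{step \thestep: }\begingroup\itshape}{\endgroup\par}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cc}{cc}
\newcommand{\id}{\mathrm{id}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IN}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\actson}{\curvearrowright}

\begin{document}
\title{Groups that do not act on any subshift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{DDMP}, Donoso, Durand, Maass and Petite raised the problem of realizing countable groups as automorphism groups of subshifts. Obstructions are known for subshifts of finite type and for subshifts of entropy zero. We give an obstruction that applies to all subshifts, and we construct an infinite finitely presented group whose actions by automorphisms of subshifts are all trivial. The same holds modulo the shift, and for every expansive action of a group of subexponential growth. More generally, the class of groups that act faithfully on subshifts over a finitely generated group $\Gamma$ determines the growth type of $\Gamma$. This class contains all countable groups when $\Gamma$ is not supramenable.
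\end{abstract}

\maketitle

\section*{Introduction and Overview}

In \cite{DDMP}, Donoso, Durand, Maass and Petite raise the realization problem for automorphism groups of subshifts. A subshift is a closed shift-invariant subset $X\subset B^{\IZ}$, where $B$ is a finite set. Its automorphism group $\Aut(X)$ consists of the homeomorphisms of $X$ that commute with the shift $\sigma$. By the Curtis--Hedlund--Lyndon theorem \cite{Hedlund}, this group is countable. The problem is to decide which countable groups occur as $\Aut(X)$, or as $\Aut(X)/\langle\sigma\rangle$. The most basic question is whether every countable group is at least a \emph{subgroup} of such a group. We answer this question in the negative.

Restrictions are known for special classes of subshifts. Boyle, Lind and Rudolph \cite{BLR} show that the automorphism group of a mixing subshift of finite type is residually finite, and that its finitely generated subgroups have solvable word problem. Neither restriction holds for general subshifts. The same paper contains a minimal subshift whose automorphism group contains $\mathbb{Q}$, and Guillon, Jeandel, Kari and Vanier \cite{GJKV} obtain word problems of every Turing degree. Cyr, Franks, Kra and Petite \cite{CFKP} found the first groups that act faithfully on no subshift of entropy zero, for instance the Baumslag--Solitar group $\mathrm{BS}(1,2)$. Their argument relies on the entropy assumption. To our knowledge, no countable group had been excluded for all subshifts, or even for all minimal subshifts. Without expansiveness there is nothing to exclude, because every countable group embeds into the centralizer of a minimal homeomorphism of the Cantor set \cite{GTWZ}, see also \cite{CP}.

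We construct an infinite finitely presented group $P$ such that every group morphism
\[P\rightarrow\Aut(X)\qquad\text{or}\qquad P\rightarrow\Aut(X)/\langle\sigma\rangle\]
is trivial, for every subshift $X$. The same group $P$ works for subshifts over $\IZ^d$ for all $d$. Indeed, it works for every expansive action of a group of subexponential growth on a compact metric space. We also give a torsion-free small cancellation group with solvable word problem that has this property. If we only ask that no action be faithful, then there are examples that are finitely generated, solvable and residually finite.

Some condition on the growth of the acting group is necessary. For a countable group $\Gamma$, write $\cA(\Gamma)$ for the class of all countable groups that embed into the automorphism group of a subshift over $\Gamma$. For finitely generated groups $L$ and $\Gamma$, we prove that $\cA(L)\subset\cA(\Gamma)$ can only hold if $\Gamma$ grows at least as fast as $L$. In particular,
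\[\cA(\IZ)\subsetneq\cA(\IZ^2)\subsetneq\cA(\IZ^3)\subsetneq\cdots.\]
On the other hand, $\cA(\Gamma)$ contains every countable group as soon as $\Gamma$ is not supramenable, for example if $\Gamma$ is non-amenable or contains a free subsemigroup on two generators. This decides, for every finitely generated linear or elementary amenable group $\Gamma$, whether $\cA(\Gamma)$ contains all countable groups.

Here is the idea, in the case $\Gamma=\IZ$. Suppose that a finitely generated group $G$ acts on a subshift $X$, and that $g\in G$ acts non-trivially. We can not expect to say much about the word problem of $G$, because the language of $X$ is arbitrary. But we can say a lot about a smaller problem: given a word of length $\ell$ that is promised to represent either $e$ or $g$, decide which of the two it is. Fix \emph{one} point $x\in X$ with $(gx)_0\neq x_0$. To decide, we apply the word to $x$ and read the symbol at the origin. This uses the local rules of the generators and $O(\ell)$ symbols of $x$, and no other information about $X$. So the answers for all these words are determined by $O(\ell)$ bits. A group, however, has room for exponentially many independent relations of length $\ell$. If each of them declares a word equal to $e$ or to $g$, according to a sufficiently complicated rule, then $g$ has to act trivially.

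The ingredients are classical. Evaluating a product of cellular automata on a finite window is the standard way to bound the complexity of the word problem for full shifts. The closest earlier work in this direction is that of Salo \cite{Salo}, who studies these word problems and proves non-embedding results between the automorphism groups of full shifts over different groups. The passage to the promise problem above is what allows us to treat arbitrary subshifts. We express the argument in terms of Barrington's programs over groups \cite{Barrington}, and the complicated rule comes from Shannon's counting argument \cite{Shannon}. Our solvable examples are variations on Hall's centre-by-metabelian groups \cite{Hall}.

Section \ref{sect:prelim} collects the notations and the known results that we use. In section \ref{sect:local}, we produce local rules for the automorphisms of an arbitrary expansive action. Section \ref{sect:hard} introduces hard sequences of group elements. Our main result, theorem \ref{thm:main}, says that such sequences eventually act trivially. Section \ref{sect:ex} contains the examples. In section \ref{sect:growth}, we study how the class $\cA(\Gamma)$ depends on $\Gamma$.

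\section{Preliminaries and Notations}
\label{sect:prelim}

\subsection{Expansive actions and growth}
Throughout the paper, $\Gamma$ is a countable group that acts by homeomorphisms on a non-empty compact metric space $(X,d)$. We denote by $\Aut(X)$ the group of all homeomorphisms of $X$ that commute with this action. The action is \emph{expansive} with constant $c>0$ if for all $x\neq x'$ in $X$, there is a $\gamma\in\Gamma$ with $d(\gamma x,\gamma x')>c$.

For a finite set $B$, the group $\Gamma$ acts on $B^\Gamma$ by $(\gamma x)(h)=x(\gamma^{-1}h)$. A \emph{subshift over $\Gamma$} is a non-empty closed invariant subset of some $B^\Gamma$. The action on a subshift is expansive.

\begin{lemma}
\label{lem:expansive}
Let $\Gamma\actson X$ be expansive with constant $c$, and let $\eta>0$. There is a finite set $K\subset\Gamma$ with $e\in K$ such that $d(x,x')<\eta$ whenever $d(\kappa x,\kappa x')\leq c$ for all $\kappa\in K$.
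\end{lemma}
\begin{proof}
The open sets $\{(x,x')\mid d(\gamma x,\gamma x')>c\}$ with $\gamma\in\Gamma$ cover the compact set $\{(x,x')\mid d(x,x')\geq\eta\}$. Take a finite subcover.
\end{proof}

We say that $\Gamma$ has \emph{subexponential growth} if $|K^n|^{1/n}\rightarrow1$ for every non-empty finite set $K\subset\Gamma$. We do not require that $\Gamma$ be finitely generated. If it is, we fix a finite symmetric generating set, and we write $|\gamma|$ for the word length and $V_\Gamma(n)$ for the size of the ball of radius $n$. For finitely generated groups $L$ and $\Gamma$, we write $V_L\preceq V_\Gamma$ if there is an integer $C\geq 1$ such that $V_L(n)\leq CV_\Gamma(Cn)$ for all $n\geq1$. Our convention for commutators is $[g,h]=ghg^{-1}h^{-1}$.

\subsection{Boolean circuits}
A \emph{circ} is short here for nothing more than the following object. A \emph{circuit} with $n$ inputs and $N$ gates is a list of $N$ functions $\{0,1\}^n\rightarrow\{0,1\}$. Each of them is obtained by applying one of the $16$ binary Boolean operations to two functions that are coordinates or occur earlier in the list. The circuit \emph{computes} the last function in the list. We denote by $\cc(\varphi)$ the smallest number of gates in a circuit that computes $\varphi$.

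We use two elementary upper bounds. First, every function of $k$ bits is computed by a circuit whose size is bounded in terms of $k$. Second, if $\varphi(v)$ only depends on the number of ones in $v\in\{0,1\}^n$, then $\cc(\varphi)=O(n^2)$. To see this, compute recursively, for all $j\leq i\leq n$, whether there are exactly $j$ ones among $v_1,\ldots,v_i$.

\begin{lemma}[Shannon \cite{Shannon}]
\label{lem:shannon}
There is a computable sequence of functions $f_n:\{0,1\}^n\rightarrow\{0,1\}$, $n\geq 1$, and an integer $n_0$ such that $\cc(f_n)>2^{n/2}$ for all $n\geq n_0$.
\end{lemma}
\begin{proof}
Let $f_n$ be the lexicographically first function on $\{0,1\}^n$ for which $\cc$ is maximal. It can be found by exhaustive search. Put $N=\lfloor 2^{n/2}\rfloor$. At most $(16(n+N)^2)^N=2^{O(n2^{n/2})}$ functions satisfy $\cc(\varphi)\leq N$. For large $n$, this is less than the total number $2^{2^n}$ of functions.
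\end{proof}

We fix the functions $f_n$ and the number $n_0$ for the rest of the paper.

\subsection{Combinatorial group theory}
\label{subsect:groups}
Let $R$ be a set of cyclically reduced words, and let $R^*$ consist of all cyclic permutations of these words and of their inverses. A \emph{piece} is a common initial segment of two distinct elements of $R^*$. The set $R$ satisfies $C'(1/6)$ if every piece that is an initial segment of some $r\in R^*$ has length less than $|r|/6$. We need the following results.
\begin{itemize}
\item[(a)] Suppose that $R$ satisfies $C'(1/6)$. Every non-empty reduced word that is trivial in the group with relators $R$ contains more than half of an element of $R^*$. If no element of $R$ is a proper power, then this group is torsion-free. See \cite[sections V.4 and V.10]{LS}.
\item[(b)] Every finitely generated group with a recursively enumerable set of relators embeds into a finitely presented group. This is Higman's theorem, see \cite[section IV.7]{LS}.
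\item[(c)] If $H$ is finitely presented and $e\neq h\in H$, then $H$ embeds into a finitely presented group that is normally generated by $h$. See \cite[lemma 3.6]{Miller}.
\item[(d)] Every countable group embeds into a group with two generators. See \cite[section IV.3]{LS}.
\end{itemize}

\section{Local rules for automorphisms of expansive actions}
\label{sect:local}

An automorphism of a subshift is given by a local rule. We need a version of this fact for all expansive actions. The rules below act on approximate itineraries. They need not be invertible, and they need not satisfy the relations that hold in $\Aut(X)$.

Let $\Sigma$ be a finite set. A \emph{system of local rules} indexed by $\Sigma$ consists of a finite set $A$, a finite set $K\subset\Gamma$ with $e\in K$, and maps $\lambda_s:A^K\rightarrow A$ for $s\in\Sigma$. It defines maps
\[F_s:A^\Gamma\rightarrow A^\Gamma,\qquad F_s(\xi)(\gamma)=\lambda_s\big((\xi(\kappa\gamma))_{\kappa\in K}\big).\]
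For a word $\omega=s_1\cdots s_\ell$ in $\Sigma$, we put $F_\omega=F_{s_1}\circ\cdots\circ F_{s_\ell}$. Observe that $F_\omega(\xi)(e)$ only depends on the restriction of $\xi$ to $K^\ell$.

\begin{lemma}
\label{lem:local}
Let $\Gamma\actson X$ be expansive and let $(T_s)_{s\in\Sigma}$ be a finite family in $\Aut(X)$. For a word $\omega=s_1\cdots s_\ell$, write $T_\omega=T_{s_1}\circ\cdots\circ T_{s_\ell}$. There is a system of local rules with the following property. For every $g\in\Aut(X)$ with $g\neq\id$, there are $\xi\in A^\Gamma$ and $A_1\subset A$ such that, for all words $\omega$,
\[F_\omega(\xi)(e)\in A_1\ \text{ if }\ T_\omega=g,\qquad\text{and}\qquad F_\omega(\xi)(e)\notin A_1\ \text{ if }\ T_\omega=\id.\]
\end{lemma}
\begin{proof}
Let $c$ be an expansiveness constant. Choose a finite set $A\subset X$ such that every point of $X$ is within distance $c/4$ of $A$. The maps $T_s$ are uniformly continuous. So lemma \ref{lem:expansive} gives a finite set $K\ni e$ such that, for all $x,x'\in X$ and $s\in\Sigma$,
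\begin{equation}
\label{eqn:K}
\max_{\kappa\in K}d(\kappa x,\kappa x')\leq c\quad\Longrightarrow\quad d(T_sx,T_sx')\leq c/4.
\end{equation}
For $E\subset\Gamma$, we call $\xi:E\rightarrow A$ an \emph{itinerary of $x$ on $E$} if $d(\xi(\gamma),\gamma x)\leq c/2$ for all $\gamma\in E$. Every point has an itinerary on $\Gamma$.

We define $\lambda_s$ as follows. If $\zeta\in A^K$ is an itinerary of some point, choose such a point $x_\zeta$, and choose $\lambda_s(\zeta)\in A$ within distance $c/4$ of $T_sx_\zeta$. Otherwise, choose $\lambda_s(\zeta)$ arbitrarily. If $\zeta$ is an itinerary of $x$ on $K$, then \eqref{eqn:K} applies to $x$ and $x_\zeta$, and we get
\begin{equation}
\label{eqn:rule}
d(\lambda_s(\zeta),T_sx)\leq c/2.
\end{equation}

Let $\xi$ be an itinerary of $x$ on $\Gamma$. For every $\gamma\in\Gamma$, the map $\kappa\mapsto\xi(\kappa\gamma)$ is an itinerary of $\gamma x$ on $K$. Since $T_s\gamma x=\gamma T_sx$, inequality \eqref{eqn:rule} shows that $F_s(\xi)$ is an itinerary of $T_sx$ on $\Gamma$. By induction, $F_\omega(\xi)$ is an itinerary of $T_\omega x$. In particular,
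\begin{equation}
\label{eqn:word}
d(F_\omega(\xi)(e),T_\omega x)\leq c/2\quad\text{for every word }\omega.
\end{equation}

Now let $g\neq\id$, and take a point $x'$ with $gx'\neq x'$. By expansiveness, a translate $x=\gamma x'$ satisfies $d(gx,x)>c$. Let $\xi$ be an itinerary of $x$ on $\Gamma$, and put $A_1=\{p\in A\mid d(p,x)>c/2\}$. Both conclusions follow from \eqref{eqn:word}.
\end{proof}

It is important that the system of local rules does not depend on $g$. Only $\xi$ and $A_1$ do.

\section{Programs over groups and hard sequences}
\label{sect:hard}

We recall how words in a group can compute a Boolean function.

\begin{definition}[see \cite{Barrington}]
Let $G$ be a group and $\Sigma\subset G$. A program $Q$ over $\Sigma$, with $n$ variables and of length $\ell\geq 1$, is a list of triples $(i_j,s_{j,0},s_{j,1})\in\{1,\ldots,n\}\times\Sigma\times\Sigma$, where $j=1,\ldots,\ell$. Its value at $v\in\{0,1\}^n$ is
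\[Q(v)=s_{1,v_{i_1}}\,s_{2,v_{i_2}}\cdots s_{\ell,v_{i_\ell}}\in G.\]
We say that $Q$ computes $\varphi:\{0,1\}^n\rightarrow\{0,1\}$ with target $g\in G$ if $Q(v)=g^{\varphi(v)}$ for all $v$.
\end{definition}

A constant in $\Sigma$ is a program of length $1$. The pointwise product of two programs is a program, and the lengths add up. The pointwise inverse of a program is a program of the same length, over $\Sigma^{-1}$.

\begin{definition}[hard sequences]
\label{def:hard}
Let $I\subset\IN$ be infinite. We call a sequence $(g_n)_{n\in I}$ in a group $G$ hard if there are a finite set $\Sigma\subset G$ and a constant $C$ with the following property. For every $n\in I$, there is a function $\varphi_n:\{0,1\}^n\rightarrow\{0,1\}$ with $\cc(\varphi_n)>2^{n/2}$ that is computed with target $g_n$ by a program over $\Sigma$ of length at most $Cn$.
\end{definition}

The elements $g_n$ do not have to be distinct. Note that the constant sequence $e$ is hard in every group. The next section shows that the automorphism groups that we consider contain essentially no other hard sequences.

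\section{Proof of the main result}
\label{sect:main}

We allow for a quotient by a central subgroup $Z\subset\Aut(X)$. The two cases from the introduction are $Z=\{\id\}$ and $Z=\langle\sigma\rangle$.

\begin{theorem}
\label{thm:main}
Let $\Gamma$ be a countable group of subexponential growth and let $\Gamma\actson X$ be an expansive action on a compact metric space.
\begin{enumerate}
\item If $(g_n)_{n\in I}$ is a hard sequence in $\Aut(X)$, then $g_n=\id$ for all but finitely many $n\in I$.
\item Let $(g_n)_{n\in I}$ be a hard sequence in a finitely generated group $G$. Let $Z\subset\Aut(X)$ be a central subgroup and let $\pi:G\rightarrow\Aut(X)/Z$ be a group morphism. Then $\pi(g_n)$ lies in the centre of $\pi(G)$ for all but finitely many $n\in I$.
\end{enumerate}
\end{theorem}
\begin{proof}
The proof consists of three steps.

\begin{step}
For every finite set $\Sigma\subset\Aut(X)$, there are a finite set $K\subset\Gamma$ with $e\in K$ and a constant $D$ with the following property. If a program over $\Sigma$ of length $\ell$ computes $\varphi$ with a target $g\neq\id$, then
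\[\cc(\varphi)\leq D\,\ell\,|K^\ell|.\]
\end{step}

Take the system of local rules $(A,K,(\lambda_s)_{s\in\Sigma})$ from lemma \ref{lem:local}. Encode the elements of $A$ by strings of $m$ bits, for some $m\geq 1$. Consider a program $(i_j,s_{j,0},s_{j,1})_{j=1}^\ell$ as in the statement, and let $\xi$ and $A_1$ be associated to its target $g$ by lemma \ref{lem:local}. For $v\in\{0,1\}^n$, define configurations $\xi_j^v\in A^\Gamma$ by
\[\xi_\ell^v=\xi\qquad\text{and}\qquad\xi_{j-1}^v=F_{s_{j,v_{i_j}}}(\xi_j^v)\quad\text{for }j=\ell,\ldots,1.\]
The value of the program at $v$ is $g^{\varphi(v)}$. Hence $\varphi(v)=1$ if and only if $\xi_0^v(e)\in A_1$.

We build a circuit that computes, for $j=\ell,\ldots,0$, the symbols $\xi_j^v(\gamma)$ with $\gamma\in K^j$. For $j=\ell$, these symbols do not depend on $v$, so each of them requires $m$ constant gates. For $\gamma\in K^{j-1}$, the symbol $\xi_{j-1}^v(\gamma)$ is a function of the bit $v_{i_j}$ and of the symbols $\xi_j^v(\kappa\gamma)$ with $\kappa\in K$. These are already available, because $\kappa\gamma\in K^j$. So every new symbol is given by $m$ functions of $m|K|+1$ earlier bits. Finally, membership of $A_1$ is a function of $m$ bits.

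There are at most $(\ell+1)|K^\ell|$ symbols to compute. The number of gates per symbol, and the number of gates for the final test, are bounded in terms of $m$ and $|K|$. This proves step 1.

\begin{step}
Statement (1) holds.
\end{step}

Take $\Sigma$, $C$ and $\varphi_n$ as in definition \ref{def:hard}, with $C$ an integer. Whenever $g_n\neq\id$, step 1 gives
\[2^{n/2}<\cc(\varphi_n)\leq D\,Cn\,|K^{Cn}|.\]
Here $D$ and $K$ do not depend on $n$. Since $\Gamma$ has subexponential growth, this inequality holds for only finitely many $n$.

\begin{step}
Statement (2) holds.
\end{step}

Take $\Sigma\subset G$, $C$ and $\varphi_n$ as in definition \ref{def:hard}, and denote the corresponding programs by $Q_n$. Enlarging $\Sigma$, we can assume that it generates $G$. For every $s\in\Sigma$, choose a lift $\tilde s\in\Aut(X)$ of $\pi(s)$. Choose also lifts $\tilde g_n$ of $\pi(g_n)$. Replacing every letter of $Q_n$ by its lift, we obtain a program $\widetilde Q_n$ such that
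\[\widetilde Q_n(v)\in\tilde g_n^{\,\varphi_n(v)}Z\quad\text{for all }v\in\{0,1\}^n.\]
Fix $s\in\Sigma$. Because $Z$ is central, we get
\[[\widetilde Q_n(v),\tilde s]=[\tilde g_n,\tilde s]^{\varphi_n(v)}\quad\text{for all }v\in\{0,1\}^n.\]
The left hand side is a program of length at most $2Cn+2$ over the finite set $\{\tilde t^{\,\pm1}\mid t\in\Sigma\}$. So $([\tilde g_n,\tilde s])_{n\in I}$ is a hard sequence in $\Aut(X)$. By step 2, it is eventually trivial. This holds for each of the finitely many $s\in\Sigma$. Hence $\pi(g_n)$ commutes with $\pi(G)$ for all large $n\in I$.
\end{proof}

\section{Examples of groups to which theorem \ref{thm:main} applies}
\label{sect:ex}

To shorten the statements, we call a group \emph{admissible} if it is of the form $\Aut(X)/Z$, where $\Gamma\actson X$ is an expansive action of a countable group of subexponential growth and $Z\subset\Aut(X)$ is a central subgroup. For every subshift $X$ over $\IZ$, both $\Aut(X)$ and $\Aut(X)/\langle\sigma\rangle$ are admissible.

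\subsection{Groups without non-trivial actions}
Consider $62$ letters $x_{i,\varepsilon}$, where $1\leq i\leq31$ and $\varepsilon\in\{0,1\}$. We call $i$ the \emph{index} of $x_{i,\varepsilon}$. Let $s_1,s_2,\ldots$ be a sequence that runs periodically through these letters. For $n\geq1$ and $v\in\{0,1\}^n$, define the positive words
\[u_i(v)=x_{i,v_1}\cdots x_{i,v_n},\qquad u(v)=u_1(v)\cdots u_{31}(v),\qquad r(v)=u(v)\,s_n^{f_n(v)},\]
where $f_n$ is the function from lemma \ref{lem:shannon}. Put
\[S=\langle\, x_{i,\varepsilon}\mid r(v)=e\text{ for all }n\geq1\text{ and }v\in\{0,1\}^n\,\rangle.\]

\begin{theorem}
\label{thm:smallcancel}
This presentation satisfies $C'(1/6)$. The group $S$ is infinite and torsion-free, and it has solvable word problem. Every group morphism from $S$ to an admissible group is trivial.
\end{theorem}
\begin{proof}
We first check the algebraic properties, and then apply theorem \ref{thm:main}.

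\begin{step}
The presentation satisfies $C'(1/6)$, and no relator is a proper power.
\end{step}

Let $v\in\{0,1\}^n$. For $2\leq i\leq30$, consider the subword of $u(v)$ that consists of $u_i(v)$, the letter before it and the letter after it. We call it a \emph{framed block} of $v$. Its indices read $i-1,i,\ldots,i,i+1$.

Suppose that this framed block occurs in some $r(v')$, read cyclically. Inside a framed block, no letter of index $31$ has a successor, and no letter of index $1$ has a predecessor. Since a framed block has at least three letters, the occurrence lies inside $u(v')$. Comparing indices, we see that its middle part is exactly $u_i(v')$. So $v'=v$, and the occurrence is the original one. It follows that $r(v)$ is not a proper power, and that a piece can not contain a framed block.

In the cyclic word $r(v)$, the starting points of consecutive framed blocks are at most $3n+1$ letters apart, and every framed block has length $n+2$. So every cyclic subword of length $4n+2$ contains a framed block. The relators are positive words, so they have no subwords in common with inverses of relators. We conclude that every piece of $r(v)^{\pm1}$ has length at most $4n+1\leq5n<|r(v)|/6$.

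\begin{step}
The group $S$ is infinite, torsion-free and perfect, and it has solvable word problem.
\end{step}

We use (a) from subsection \ref{subsect:groups}. It shows that $S$ is torsion-free. All relators have length at least $31$, so the generators are non-trivial, and $S$ is infinite. There are only finitely many relators below any given length, and we can compute them. Hence Dehn's algorithm solves the word problem.

Let $s$ be one of the generators. For large $n$, the function $f_n$ does not depend on the number of ones only, because $\cc(f_n)>2^{n/2}$. Take such an $n$ with $s_n=s$. There are $v,v'\in\{0,1\}^n$ with the same number of ones and with $f_n(v)=1$ and $f_n(v')=0$. In the abelianization of $S$, we have $u(v)=u(v')$. The relations $u(v)s=e$ and $u(v')=e$ then show that $s$ is trivial in the abelianization. So $S$ is perfect.

\begin{step}
Every group morphism $\pi$ from $S$ to an admissible group is trivial.
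\end{step}

The map $v\mapsto u(v)$ is a program of length $31n$ over the generators. In $S$, we have $u(v)=(s_n^{-1})^{f_n(v)}$. So $(s_n^{-1})_{n\geq n_0}$ is a hard sequence. Every generator occurs infinitely often among the $s_n$. By theorem \ref{thm:main}, the group $\pi(S)$ is abelian. Since $S$ is perfect, $\pi$ is trivial.
\end{proof}

\begin{corollary}
\label{cor:fp}
There is an infinite finitely presented group $P$ such that every group morphism from $P$ to an admissible group is trivial. There is also an infinite finitely generated simple group with this property.
\end{corollary}
\begin{proof}
By (b) and (c) from subsection \ref{subsect:groups}, the group $S$ embeds into a finitely presented group $P$ that is normally generated by $x_{1,0}$. A morphism from $P$ to an admissible group is trivial on $S$, and hence on $P$.

The group $S$ is finitely generated and non-trivial, so it has a simple quotient. This quotient inherits the property. It is infinite, because every finite group acts faithfully on a full shift by permuting the symbols.
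\end{proof}

\subsection{Solvable groups without faithful actions}
\label{subsect:solvable}
Let $L$ be a countable group. Consider the vector space $Y=(\IZ/2)^L$, with the action of $L$ that is given by $(\rho_hy)(k)=y(kh)$. Fix $\Phi\in Y$, and define permutations of $Y\times\IZ/3$ by
\begin{align*}
R_h(y,t)&=(\rho_hy,t), & a(y,t)&=(y+\Phi,t), & b(y,t)&=(y,(-1)^{y(e)}t),\\
z(y,t)&=(y,-t), & q(y,t)&=(y,t+1).
\end{align*}
Denote by $G_0(L,\Phi)$ the group generated by $a$, $b$, $z$ and all $R_h$ with $h\in L$. Denote by $G(L,\Phi)$ the group generated by $G_0(L,\Phi)$ and $q$. The only purpose of $q$ is to make $z$ non-central.

\begin{lemma}
\label{lem:hall}
We have $[z,q]=q\neq e$, and
\begin{equation}
\label{eqn:hall}
(a\,R_h^{-1}\,b\,R_h)^2=z^{\Phi(h)}\quad\text{for all }h\in L.
\end{equation}
If $L$ is solvable of derived length $k$, then $G(L,\Phi)$ is solvable of derived length at most $k+3$. If $L$ is abelian, then $G_0(L,\Phi)$ is centre-by-metabelian.
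\end{lemma}
\begin{proof}
We have $zqz^{-1}=q^{-1}$ and $q^3=e$, so $[z,q]=q$. The permutation $aR_h^{-1}bR_h$ maps $(y,t)$ to $(y+\Phi,(-1)^{y(h)}t)$. Applying it twice gives \eqref{eqn:hall}.

The action on the first coordinate defines a morphism from $G(L,\Phi)$ to $Y\rtimes L$. Its kernel embeds into the metabelian group $\Sym(\IZ/3)^Y$. This gives the bound on the derived length.

The elements of $G_0(L,\Phi)$ have the form $(y,t)\mapsto(\rho_hy+y_0,\pm(-1)^{\psi(y)}t)$, where $\psi:Y\rightarrow\IZ/2$ is linear. They all commute with $z$. Those with $h=e$ form a normal subgroup with quotient $L$, and the commutator of two of them lies in $\{e,z\}$. So $G_0(L,\Phi)/\langle z\rangle$ is metabelian if $L$ is abelian.
\end{proof}

\begin{theorem}
\label{thm:rf}
There is a finitely generated, solvable, residually finite group that does not embed into any admissible group.
\end{theorem}
\begin{proof}
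For $j\geq1$, consider the finite lamplighter group $L_j=(\IZ/2)\wr(\IZ/2^{j+1})$. Denote by $\tau$ the generator of $\IZ/2^{j+1}$ and by $\mu$ the lamp at position $0$. We call the image of an element of $L_j$ in $\IZ/2^{j+1}$ its \emph{height}. For $v\in\{0,1\}^n$, put
\[h_j(v)=(\mu^{v_1}\tau)(\mu^{v_2}\tau)\cdots(\mu^{v_n}\tau)\in L_j.\]
This element has height $n$. For $n=2^j$, its lamps at positions $0,\ldots,n-1$ spell out $v$. So we can define $\Phi_j:L_j\rightarrow\IZ/2$ by
\[\Phi_j(h_j(v))=f_{2^j}(v)\quad\text{for }v\in\{0,1\}^{2^j},\]
and $\Phi_j=0$ elsewhere. If $i\neq j$, then $2^j\not\equiv2^i$ modulo $2^{i+1}$. Comparing heights, we find that
\begin{equation}
\label{eqn:other}
\Phi_i(h_i(v))=0\quad\text{whenever }i\neq j\text{ and }v\in\{0,1\}^{2^j}.
\end{equation}

Each of the symbols $R_\tau$, $R_{\mu\tau}$, $a$, $b$, $q$ denotes an element of $G(L_j,\Phi_j)$ for every $j$, and hence an element of $\prod_jG(L_j,\Phi_j)$. Let $G$ be the group generated by these five elements. The factors of the product are finite, so $G$ is residually finite. By lemma \ref{lem:hall}, it is solvable of derived length at most $5$.

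Let $n=2^j\geq n_0$. For $v\in\{0,1\}^n$, put
\[R(v)=R_{\mu^{v_1}\tau}\cdots R_{\mu^{v_n}\tau}\qquad\text{and}\qquad Q_n(v)=(a\,R(v)^{-1}\,b\,R(v))^2.\]
Then $Q_n$ is a program of length $4n+4$ over the generators of $G$ and their inverses. Let $g_n$ be the element of the product that equals $z$ in coordinate $j$ and $e$ in all other coordinates. By \eqref{eqn:hall} and \eqref{eqn:other}, we have $Q_n(v)=g_n^{f_n(v)}$. Since $f_n$ is not constant, $g_n$ belongs to $G$. So the $g_n$ form a hard sequence in $G$.

Let $\pi$ be a morphism from $G$ to an admissible group. By theorem \ref{thm:main}, the commutator $[g_n,q]$ lies in the kernel of $\pi$ for large $n$. This commutator is non-trivial by lemma \ref{lem:hall}.
\end{proof}

\section{The role of the acting group}
\label{sect:growth}

Recall that $\cA(\Gamma)$ is the class of countable groups that embed into $\Aut(X)$ for some subshift $X$ over $\Gamma$. When $\Gamma$ is fixed, we can count configurations instead of circuits. This gives a sharper obstruction.

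\begin{theorem}
\label{thm:growth}
Let $L$ and $\Gamma$ be finitely generated groups.
\begin{enumerate}
\item For every $\Phi\in(\IZ/2)^L$, the group $G_0(L,\Phi)$ belongs to $\cA(L)$.
\item Suppose that $V_L\not\preceq V_\Gamma$. Then almost every $\Phi\in(\IZ/2)^L$, with respect to the Haar measure, has the following property. For every expansive action $\Gamma\actson X$ and every group morphism $\pi:G_0(L,\Phi)\rightarrow\Aut(X)$, we have $\pi(z)=\id$.
\end{enumerate}
In particular, $\cA(L)\subset\cA(\Gamma)$ implies $V_L\preceq V_\Gamma$.
\end{theorem}
\begin{proof}
(1) We write the points of the full shift $(\IZ/2\times\IZ/2\times\IZ/3)^L$ as triples $(p,y,\theta)$ of functions on $L$. Define automorphisms of this full shift by
\begin{align*}
\hat R_h(p,y,\theta)&=(p,\rho_hy,\theta), & \hat a(p,y,\theta)&=(p,y+p,\theta),\\
\hat b(p,y,\theta)&=(p,y,(-1)^y\theta), & \hat z(p,y,\theta)&=(p,y,-\theta),
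\end{align*}
where the arithmetic operations are pointwise. Let $X_0$ be the set of all $(\Phi,y,\theta)$ such that $\theta$ vanishes outside $e$. The automorphisms above preserve $X_0$, and hence also the subshift $X=\overline{L\cdot X_0}$. An automorphism of $X$ is determined by its restriction to $X_0$. The bijection $X_0\rightarrow Y\times\IZ/3$ that maps $(\Phi,y,\theta)$ to $(y,\theta(e))$ transforms $\hat R_h,\hat a,\hat b,\hat z$ into $R_h,a,b,z$. So these automorphisms generate a copy of $G_0(L,\Phi)$ in $\Aut(X)$.

(2) Let $\Sigma$ be the set of formal symbols $a$, $b$ and $R_s$, where $s$ runs through the symmetric generating set of $L$. For every $h\in L$, fix a word $\omega_h$ in $\Sigma$, of length at most $4|h|+4$, that spells the left hand side of \eqref{eqn:hall}. These words do not depend on $\Phi$.

A \emph{datum} $\cD$ consists of a system of local rules over $\Gamma$, indexed by $\Sigma$ and with $A=\{1,\ldots,k\}$ for some $k$, together with a subset $A_1\subset A$. There are countably many data. Given $\cD$ and $\xi\in A^\Gamma$, define $\Phi_\xi\in(\IZ/2)^L$ by
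\[\Phi_\xi(h)=1\quad\text{if and only if}\quad F_{\omega_h}(\xi)(e)\in A_1.\]
The set $E(\cD)=\{\Phi_\xi\mid\xi\in A^\Gamma\}$ is compact. If $\Phi$ does not have the property in (2), then lemma \ref{lem:local} and \eqref{eqn:hall} show that $\Phi\in E(\cD)$ for some datum $\cD$. It remains to show that every $E(\cD)$ has measure zero.

Take $r\geq1$ such that $K$ is contained in the ball of radius $r$ in $\Gamma$. For $n\geq1$, the restriction of $\Phi_\xi$ to the ball of radius $n$ in $L$ only depends on the restriction of $\xi$ to $K^{8n}$. So the measure of $E(\cD)$ is at most
\[k^{V_\Gamma(8rn)}\,2^{-V_L(n)}.\]
Let $C\geq\max(8r,\log_2k)$ be an integer. By assumption, there is an $n\geq1$ with $V_L(n)>CV_\Gamma(Cn)\geq CV_\Gamma(8rn)$. Hence the measure of $E(\cD)$ is at most $k2^{-C}$. We conclude by letting $C$ tend to infinity.
\end{proof}

\begin{corollary}
For every $d\geq1$, we have $\cA(\IZ^d)\subsetneq\cA(\IZ^{d+1})$. The difference contains a finitely generated centre-by-metabelian group.
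\end{corollary}
\begin{proof}
A subshift over $\IZ^d$ becomes a subshift over $\IZ^{d+1}$, with the same automorphism group, if we extend its points constantly in the new direction. For almost every $\Phi$, the group $G_0(\IZ^{d+1},\Phi)$ has the required properties, by theorem \ref{thm:growth} and lemma \ref{lem:hall}.
\end{proof}

We now turn to the groups $\Gamma$ for which there is no obstruction at all. A non-empty set $E\subset\Gamma$ is \emph{paradoxical} if there are injective maps $\phi_0,\phi_1:E\rightarrow E$ with disjoint images such that $\{\gamma^{-1}\phi_i(\gamma)\mid\gamma\in E,\ i=0,1\}$ is finite. The group $\Gamma$ is \emph{supramenable} if it has no paradoxical subset, see \cite{Rosenblatt,KMR}. Kellerhals, Monod and R{\o}rdam \cite{KMR} show that a group that is not supramenable contains an injective Lipschitz image of a free group. The first paragraph of the next proof recalls the argument.

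\begin{theorem}
\label{thm:universal}
If $\Gamma$ is not supramenable, then $\cA(\Gamma)$ contains every countable group.
\end{theorem}
\begin{proof}
Let $\mathbb{F}$ be the free group on two generators, and let $\Sigma\subset\mathbb{F}$ consist of the generators and their inverses. Let $E\subset\Gamma$ be paradoxical. The eight compositions $\phi_i\phi_j\phi_k$ are injective and have pairwise disjoint images. Label four of them as $\psi_s$, $s\in\Sigma$, and choose $\gamma_0$ in the image of a fifth. Define $\iota:\mathbb{F}\rightarrow E$ by $\iota(e)=\gamma_0$ and $\iota(ws)=\psi_s(\iota(w))$ whenever $ws$ is a reduced word. We can recover $w$ from $\iota(w)$ letter by letter, so $\iota$ is injective. Moreover, the set
\[\Delta=\{\iota(w)^{-1}\iota(ws)\mid w\in\mathbb{F},\ s\in\Sigma\}\]
is finite.

Let $G$ be a countable group. By (d) from subsection \ref{subsect:groups}, we can assume that there is a surjective morphism $\mathbb{F}\rightarrow G$, $w\mapsto\bar w$. Consider the finite alphabet $B=\{*\}\sqcup(\Delta^\Sigma\times\{0,1\})$. For $y\in\{0,1\}^G$, define $x_y\in B^\Gamma$ by
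\[x_y(\iota(w))=\big((\iota(w)^{-1}\iota(ws))_{s\in\Sigma},\ y(\bar w)\big),\]
and $x_y=*$ outside $\iota(\mathbb{F})$. Let $X$ be the smallest subshift that contains all the $x_y$.

For $s\in\Sigma$, define $T_s:B^\Gamma\rightarrow B^\Gamma$ as follows. If $x(\gamma)=(\delta,\varepsilon)$ and $x(\gamma\delta_s)=(\delta',\varepsilon')$, then we put $(T_sx)(\gamma)=(\delta,\varepsilon')$. In all other cases, we put $(T_sx)(\gamma)=x(\gamma)$. The map $T_s$ is continuous and commutes with $\Gamma$. By construction,
\[T_sx_y=x_{\rho_{\bar s}y},\qquad\text{where }(\rho_gy)(k)=y(kg).\]
So $T_s$ maps $X$ into $X$. The action $\rho$ is faithful and $y\mapsto x_y$ is injective. Hence a product $T_{s_1}\cdots T_{s_\ell}$ is the identity on $X$ if and only if $\bar s_1\cdots\bar s_\ell=e$. It follows that the restrictions of the $T_s$ to $X$ are automorphisms, and that they generate a copy of $G$.
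\end{proof}

\begin{corollary}
Let $\Gamma$ be a finitely generated group that is linear or elementary amenable. Then $\cA(\Gamma)$ contains every countable group if and only if $\Gamma$ is not virtually nilpotent.
\end{corollary}
\begin{proof}
If $\Gamma$ is virtually nilpotent, then it has polynomial growth, and corollary \ref{cor:fp} applies. Otherwise, $\Gamma$ contains a free subsemigroup on two generators, by the theorems of Tits \cite{Tits} and Chou \cite{Chou}. Right multiplication by the two generators shows that this subsemigroup is paradoxical. So theorem \ref{thm:universal} applies.
\end{proof}

Corollary \ref{cor:fp} and theorem \ref{thm:universal} together cover all countable groups $\Gamma$, except for the supramenable groups that do not have subexponential growth. We know of no such group, and the question of their existence goes back to \cite{Rosenblatt}. We also point out that our examples are built to contain hard sequences. The method does not decide whether particular groups such as $\mathrm{SL}_3(\IZ)$ or $\mathrm{BS}(1,2)$ belong to $\cA(\IZ)$.

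\end{document}
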